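\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\usepackage[authoryear,round]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pn}{\mathbb P_n}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\1}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

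\title{Minimax Efficiency at Ties:\\ A Sharp Threshold for Marginal-Integral Functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Averages of a maximum of affine functions of conditional means, such as optimal treatment values, lose pathwise differentiability at ties. Xu and Guo (2026) derived a variance bound for robust asymptotically linear estimators of these targets and gave sufficient conditions for attaining it. We determine exactly when their bound is the minimax risk over all estimators. Suppose the conditional means have H\"older smoothness $\beta$ in $d$ dimensions, near ties have margin exponent $\gamma$, and the propensities are known or sufficiently smooth. If $\beta\gamma>d/2$, the bound is attained uniformly and cannot be lowered. If $\beta\gamma=d/2$, the root-$n$ rate is attainable but the bound is not, although it remains attainable on laws without ties. If $\beta\gamma<d/2$, the minimax error has exact order $\{n^{\beta}(\log n)^{\beta+d}\}^{-(1+\gamma)/(2\beta+d)}$, and no estimator is root-$n$ consistent at every law. The upper bound in the last case uses multiscale debiased weights. Taking $\gamma=0$ also closes the logarithmic gap left by Lepski, Nemirovski and Spokoiny (1999) for estimating the $L^1$ norm over H\"older balls.
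\end{abstract}

\section{Introduction}\label{sec:intro}

Optimal treatment values, $L^1$ calibration errors, and covariate-assisted Balke--Pearl bounds share one form. Each takes the largest of finitely many affine functions of conditional means, called branches, and averages it over the covariates. When several branches are tied on a set of positive probability, the target is in general not pathwise differentiable and has no regular estimator in the nonparametric model \citep{HP,LvdL}.

\citet{XG26} proposed an efficiency theory for this situation. They minimize variance over robust asymptotically linear unbiased (RALU) estimators and obtain an explicit bound $V(P)$ (their Theorems~4.4, 5.7 and~5.17). They identify it with a convolution bound for submodels that preserve the ties (Corollary~6.2). They also attain it at a fixed law under a margin condition and a rate condition (Theorem~5.11). These results do not say whether the rate condition is necessary, or what an estimator outside the class can achieve when it fails. Their discussion lists a locally uniform version of the bound as an open direction.

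We answer these questions on H\"older classes. Let the conditional means have smoothness $\beta$ on $[0,1]^d$, and let a positive gap of at most $t$ have probability $O(t^\gamma)$. The excess minimax risk on a set $\cQ$ of laws is
\begin{equation}\label{eq:excess}
\cR_n(\cQ)=\inf_{T_n}\,\sup_{Q\in\cQ}\Bigl[n\,\E_Q\{T_n-\Psi(Q)\}^2-V(Q)\Bigr],
\end{equation}
where $\Psi$ is the target and the infimum is over all estimators. Our main result is that, on the whole class and on every neighbourhood of an interior tied law,
\begin{equation}\label{eq:intro-main}
\cR_n(\cQ)\ \begin{cases}
\to0,&\beta\gamma>d/2,\\
\asymp1,&\beta\gamma=d/2,\\
\asymp n\rho_n^2\to\infty,&\beta\gamma<d/2,
\end{cases}
\qquad
\rho_n=\bigl\{n^{\beta}(\log n)^{\beta+d}\bigr\}^{-\frac{1+\gamma}{2\beta+d}}.
\end{equation}

Sufficient conditions for root-$n$ inference at ties go back to \citet{LvdL} and \citet{SLS}. \citet{Whitehouse} use softmax smoothing, and \citet{XG25} choose the weights at a binary tie to minimize variance. These procedures evaluate a rule built from a fitted regression, and they require its regret to be $o(n^{-1/2})$. For the estimator of \citet{XG26}, a tolerance $\tau_n$ must dominate the sup-norm error of the fit and satisfy $\tau_n\ll n^{-1/\{2(1+\gamma)\}}$. At the H\"older sup-norm rate, such a tolerance exists exactly when $\beta\gamma>d/2$. By~\eqref{eq:intro-main}, no other construction attains the bound on a class with ties outside this range.

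Our contributions are as follows.
\begin{enumerate}[wide=0pt,label={\textup{(\roman*)}},itemsep=3pt]
\item Theorem~\ref{thm:main} proves~\eqref{eq:intro-main} for every $\beta>0$, $\gamma\ge0$ and $d\ge1$. It imposes no robustness, linearity or regularity requirement on the estimator. It covers treatment-specific and jointly observed branches, including singular branch covariances.
\item Below the threshold, attainment fails even law by law (Corollary~\ref{cor:pointwise}).
\item At the threshold, the loss is caused by the ties. Without them the bound is attained, although no tolerance meets the rate condition above (Theorem~\ref{thm:tiefree}).
\item With two treatments and a design of full support, a tie on part of the population forces $\beta\gamma\le1$ (Proposition~\ref{prop:partial}). For $d\ge2$, such laws never lie above the threshold.
\item We obtain the exact minimax rate for the $L^1$ norm of a H\"older function in Gaussian white noise (Corollary~\ref{cor:L1}).
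\end{enumerate}

The closest work on minimax rates concerns nonsmooth functionals in Gaussian models. \citet{LNS} estimated the $L^1$ norm over one-dimensional H\"older balls at rate $(n\log n)^{-\beta/(2\beta+1)}$, with a lower bound smaller by a power of $\log n$. \citet{HJM} matched this upper bound on Besov balls with finite integrability index. They left the H\"older case open and expected the same rate there. We find that the H\"older rate is faster by a factor $(\log n)^{1/(2\beta+1)}$. \citet{CL} treat normal means, and \citet{CCT} find an elbow when the number of nonzero means is the square root of the dimension. Our threshold is the counterpart of that elbow, and $\rho_n$ is, up to logarithms, the classification rate of \citet{AT}.

Several of our tools are borrowed. Moment-matched priors, and approximation of a kink by a function with an unbiased estimator, come from \citet{LNS} and \citet{CL}. Estimating Taylor terms from independent subsamples is discussed by \citet{JH} and developed by \citet{KL}. \citet{Robins} limit the high-resolution factors in higher-order corrections. The parametric lower bound applies the van Trees argument \citep{GL} to smoothed versions of the tie-preserving paths of \citet{XG26}, and we combine it with a sparse mixture of the kind used in signal detection \citep{IS}. The additional ingredient is a weight that separates the regression into scales and uses a different Taylor order at each scale.

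Other related work addresses different questions. \citet{PS} study the role of the margin condition in lower confidence bounds for optimal welfare. \citet{CCG} establish root-$n$ normality when the treatment effect has a regular zero set. \citet{Levis} and \citet{KS} study bounds whose conditional optimizer is unique.

Section~\ref{sec:setup} defines the model, Section~\ref{sec:main} states the results, and Section~\ref{sec:est} constructs the estimators. Section~\ref{sec:disc} discusses what remains open. The proofs follow it.

We write $\ell=\log n$, $\Pn$ for the empirical mean, and $\supp P_X$ for the covariate support. Covariate distances use the maximum norm, with balls $B(x,r)$. The constants $c,C>0$ may change between lines and do not depend on $n$. They depend only on the model in upper bounds, and may also depend on the neighbourhood in lower bounds. Estimators may be randomized.

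\section{Setup}\label{sec:setup}

\subsection{Observation model and target functional}

The data are $n$ independent copies of $O=(X,A,Y)$, with $X\in[0,1]^d$, $A\in\{1,\dots,K\}$ and $Y\in[0,1]^p$. Let $\pi_a(x)=P(A=a\mid X=x)$, and let $\mu_a(x)$ and $\Sigma_a(x)$ be the mean and covariance of $Y$ given $X=x$, $A=a$. Conditional laws are specified at every point of the cube. Stack the means into $\mu(x)\in\R^{Kp}$.

The branches are $g_j(x,z)=b_j^\top z+b_{j0}(x)$ for $j$ in a finite set $\cJ$. The slopes $b_j\in\R^{Kp}$ are known and distinct, and the offsets $b_{j0}$ are known and continuous. Put
\[
u_j(x)=g_j\{x,\mu(x)\},\qquad m(x)=\max_ju_j(x),\qquad \Psi(P)=\E_P[m(X)].
\]
The gaps are $\Delta_j=m-u_j$, and the active set is $\cA^*(x)=\{j:\Delta_j(x)=0\}$. The smallest positive gap is $\Delta_+(x)$, with $\Delta_+(x)=\infty$ if every branch is active.

The optimal treatment value has $p=1$, with the coordinate vectors as slopes. Jointly observed scores have $K=1$. For $L^1$ calibration, $K=p=1$ and the slopes are $\pm1$. For Balke--Pearl bounds, $A$ is the instrument and $Y$ lists the indicators of three of the four treatment--outcome cells.

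\subsection{The variance bound}

Let $\varphi(O)\in\R^{Kp}$ have blocks $\varphi_a=\mu_a(X)+\1\{A=a\}\{Y-\mu_a(X)\}/\pi_a(X)$. Its conditional mean is $\mu(X)$, and its conditional covariance is $\Gamma=\operatorname{diag}(\Sigma_1/\pi_1,\dots,\Sigma_K/\pi_K)$. Let $\lambda(x)$ minimize $\lambda^\top\Gamma(x)\lambda$ over the affine hull of $\{b_j:j\in\cA^*(x)\}$. Define
\begin{equation}\label{eq:V}
D_P=m(X)-\Psi(P)+\lambda(X)^\top\{\varphi(O)-\mu(X)\},\qquad
V(P)=\E_PD_P^2=\Var_P\,m+\E_P[\lambda^\top\Gamma\lambda].
\end{equation}
This is the bound of \citet[Theorems~5.7, 5.17 and~6.1]{XG26}, whose quadratic program runs over unit-sum weights on the active set. For treatment values, $\lambda^\top\Gamma\lambda=(\sum_{a\in\cA^*}\pi_a/\Sigma_a)^{-1}$. The slopes may be linearly dependent, so the covariance matrix of the branch scores may be singular.

\subsection{Standing conditions}

For $s>0$, the H\"older norm $\|f\|_s$ is the largest sup-norm of a derivative of order less than $s$, plus the largest $(s-k)$-H\"older constant of a derivative of order $k=\lceil s\rceil-1$. It is applied to each coordinate of a vector or matrix.

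\begin{assumption}[The model]\label{ass:model}
Fix $\beta>0$, $\gamma\ge0$, $0<\beta_0<\min(\beta,1)$, and positive constants $C_X,L,\sigma_0,\pi_0$ and $C_M\ge2$. The class $\cP$ consists of the laws satisfying:
\begin{enumerate}[wide=0pt,label={(P\arabic*)},itemsep=2pt]
\item \textbf{Design.} $P_X$ has a Lebesgue density at most $C_X$, and $P_X\{B(x,r)\}\ge r^d/C_X$ for $x\in\supp P_X$ and $0<r\le1$.
\item \textbf{Outcomes.} For each $a$, $\|\mu_a\|_\beta\le L$, $\|\Sigma_a+\mu_a\mu_a^\top\|_{\beta_0}\le L$, and $\Sigma_a\succeq\sigma_0^2I$.
\item \textbf{Margin.} $P_X(\Delta_+\le t)\le C_Mt^\gamma$ for all $t>0$.
\item \textbf{Propensities.} $\pi_a\ge\pi_0$. Either $\pi$ is one known function throughout the class, or $\|\pi_a\|_\alpha\le L$ for a fixed $\alpha$ with $\alpha/(2\alpha+d)>\min(\beta\gamma,d/2)/(2\beta+d)$.
\end{enumerate}
\end{assumption}

Condition (P1) is a form of the strong density assumption of \citet{AT}. It allows a disconnected support, and hence discrete strata. Condition (P3) allows exact ties and is void when $\gamma=0$. For $\beta\gamma\ge d/2$, condition (P4) is the usual product-rate requirement. All our lower bounds keep the propensities fixed.

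\begin{definition}[Interior and tied laws]
A law $P\in\cP$ is \emph{interior} if (P1)--(P3) hold with $(C_X,L,\sigma_0,C_M)$ replaced by $(C_X/5^d,L/2,2\sigma_0,C_M/2)$, and the conditional third moments of $Y$ have finite norm $\|\cdot\|_{\beta_0}$. It is \emph{tied} if at least two branches are active at every point of some open cube in $\supp P_X$. We write $\cP(P,\eta)$ for the laws of $\cP$ within total variation distance $\eta$ of $P$.
\end{definition}

Interiority only leaves room to perturb the law. For treatment values with $K\ge2$, uniform covariates and Bernoulli$(1/2)$ outcomes give an interior tied law whenever $C_X\ge5^d$, $L\ge1$ and $\sigma_0\le1/4$.

\section{The minimax threshold}\label{sec:main}

\subsection{The three regimes}

\begin{theorem}[Sharp threshold and minimax rates]\label{thm:main}
Let $P$ be an interior tied law, let $\eta>0$, and let $\cP(P,\eta)\subseteq\cQ\subseteq\cP$.
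\begin{enumerate}[wide=0pt,label={\textup{(\roman*)}},itemsep=3pt]
\item If $\beta\gamma>d/2$, then $\cR_n(\cQ)\to0$, and one estimator satisfies
\begin{equation}\label{eq:AL}
\sup_{Q\in\cP}\,n\,\E_Q\{T_n-\Psi(Q)-\Pn D_Q\}^2\to0.
\end{equation}
This part does not require $P$ to be tied.
\item If $\beta\gamma=d/2$, then $0<\liminf_n\cR_n(\cQ)\le\limsup_n\cR_n(\cQ)<\infty$.
\item If $\beta\gamma<d/2$, then $\inf_{T_n}\sup_{Q\in\cQ}\E_Q\{T_n-\Psi(Q)\}^2\asymp\rho_n^2$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} shows that $V$ is the minimax benchmark over all estimators if and only if $\beta\gamma>d/2$. The threshold has a counting explanation. Divide the tied region into cells of side $h\asymp n^{-1/(2\beta+d)}$, the scale at which a bump of height $h^\beta$ is comparable to the noise. There are about $h^{-d}$ cells, and the margin condition allows about $h^{\beta\gamma-d}$ of them to carry a bump. Bumps with random signs in $h^{-d/2}$ random cells cannot be detected reliably, and they move the target by a multiple of $n^{-1/2}$. The margin condition excludes this configuration exactly when $\beta\gamma>d/2$.

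\subsection{Attainment at a fixed law}

The RALU definition asks for an expansion at each law separately. Below the threshold, this weaker demand cannot be met either.

\begin{corollary}[Failure of pointwise attainment]\label{cor:pointwise}
Let $\beta\gamma<d/2$, let $P$ be interior and tied, and let $\eta>0$. For every estimator sequence and every sequence $\epsilon_n\to0$, there is a fixed $Q\in\cP(P,\eta)$ with
\[
\limsup_n Q^n\{|T_n-\Psi(Q)|\ge\epsilon_n\rho_n\}\ge1/4.
\]
In particular, no estimator is root-$n$ consistent at every law of $\cP$.
\end{corollary}

\subsection{The role of ties}

\begin{theorem}[Attainment at the threshold without ties]\label{thm:tiefree}
If $\beta\gamma\ge d/2$, one estimator satisfies~\eqref{eq:AL} with the supremum restricted to laws under which $\cA^*(X)$ is almost surely a singleton.
\end{theorem}

Together with Theorem~\ref{thm:main}(ii), this separates tied from untied laws at $\beta\gamma=d/2$. The next result shows that the boundary and the region below it are the relevant cases for partial ties in a connected population.

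\begin{proposition}[Partial ties]\label{prop:partial}
Suppose there are two branches with constant offsets. If $P\in\cP$ has $\supp P_X=[0,1]^d$ and $0<P_X(u_1=u_2)<1$, then $\beta\gamma\le1$.
\end{proposition}

If such a law is interior and tied, then for $d\ge2$ no estimator attains $V$ uniformly on a neighbourhood of it. For $d\ge3$ the root-$n$ rate is lost as well. Regime (i) does contain partial ties when $d=1$, and in any dimension when the tied subpopulation is a separate stratum.

\subsection{The \texorpdfstring{$L^1$}{L1} norm of a H\"older function}

\begin{corollary}[Exact rate in white noise]\label{cor:L1}
Observe $dZ=f\,dx+n^{-1/2}dW$ on $[0,1]^d$. For every $\beta,L>0$,
\[
\inf_{T_n}\sup_{\|f\|_\beta\le L}\Bigl\{\E_f\Bigl(T_n-\int|f|\Bigr)^2\Bigr\}^{1/2}\asymp n^{-\frac{\beta}{2\beta+d}}(\log n)^{-\frac{\beta+d}{2\beta+d}}.
\]
\end{corollary}

Corollary~\ref{cor:L1} is compatible with the slower Besov rate of \citet{HJM}. Our estimator relies on a pilot fit that is accurate at every point, which restricts the interval on which the kink must be approximated. A Besov ball with finite integrability index contains rare tall bumps, and the same pilot guarantee is unavailable there.

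\section{Attainment by cross-fitted estimators}\label{sec:est}

\subsection{A common form}

Split the sample into two balanced halves. Each serves once for evaluation, with the other half used for training. Divide the training half into a \emph{pilot} of size $\lfloor n/4\rfloor$ and a \emph{reserve}. Put
\[
h_n=(\ell/n)^{1/(2\beta+d)},\qquad r_n=h_n^\beta,\qquad\text{so that}\qquad nh_n^dr_n^2=\ell,\quad\rho_n=(r_n/\ell)^{1+\gamma}.
\]
The local polynomial fits of Section~\ref{sec:lp}, applied to the pilot, give $\widehat\mu$, $\widehat\pi$, $\widehat\Gamma$ and $\widehat u_j=g_j(\cdot,\widehat\mu)$. We clip $\widehat\mu$ to $[0,1]$ and $\widehat\pi$ to $[\pi_0,1]$. For a constant $C_1$, outside an event of probability $n^{-2}$, the following hold uniformly on $\supp P_X$:
\begin{equation}\label{eq:good}
|\widehat\mu-\mu|\vee\max_j|\widehat u_j-u_j|\le C_1r_n,\qquad|\widehat\pi-\pi|\le C_1s_n,\qquad|\widehat\Gamma-\Gamma|\le n^{-c}.
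\end{equation}
Here $s_n=(\ell/n)^{\alpha/(2\alpha+d)}$, or $s_n=0$ if $\pi$ is known. Call this event $\cE$. By (P4),
\begin{equation}\label{eq:product}
r_ns_n\le n^{-c}\max(n^{-1/2},\rho_n).
\end{equation}
Define the tolerance set $\widehat S(x)=\{j:\widehat u_j(x)\ge\max_i\widehat u_i(x)-2C_1r_n\}$. On $\cE$ and on $\supp P_X$,
\begin{equation}\label{eq:face}
\cA^*\subseteq\widehat S,\qquad\Delta_j\le4C_1r_n\quad(j\in\widehat S).
\end{equation}

Given real weights $\widehat\omega_j(x)$ that sum to one and depend only on the training half, average
\[
\widehat f(O)=\sum_j\widehat\omega_j(X)\,g_j\{X,\widehat\varphi(O)\}
\]
over the evaluation half. Here $\widehat\varphi$ is $\varphi$ with fitted nuisances. Clip this average to a fixed interval containing the range of $\Psi(Q)+D_Q$ for all $Q\in\cP$. The estimator $T_n$ is the size-weighted mean of the two clipped averages. Only the weights differ between the regimes.

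\subsection{Minimum-variance and plug-in weights}

Above the threshold, we take weights on $\widehat S$ that minimize $\widehat\lambda^\top\widehat\Gamma\widehat\lambda$, where $\widehat\lambda=\sum_j\widehat\omega_jb_j$. Among minimizers we choose the shortest vector $\widehat\omega$, and we use equal weights if $\widehat\Gamma$ is not positive definite. This is the construction of \citet{XG26}.

For the root-$n$ rate at the threshold, we fit $\mu$ on the reserve with bandwidth $n^{-1/(2\beta+d)}$ and put all weight on a branch with the largest fitted value.

\subsection{Multiscale debiased weights}\label{sec:debiased}

Below the threshold, the weights must resolve gaps of order $r_n/\ell$, which is smaller than the error of the pilot. We therefore construct weights that are noisy but have the right expectation. Let $\delta=r_n/(\kappa\ell)$ for a small constant $\kappa\in(0,1)$.

\emph{A smooth selection rule.} Fix an even integer $s>\gamma+2$. Let $W_j$, $j\in\cJ$, be independent with density proportional to $\{\sin(w/s)/w\}^s$. For nonempty $S\subseteq\cJ$ and $y\in\R^\cJ$, let $w_j^S(y)$ be the probability that $j$ maximizes $y_i+\delta W_i$ over $i\in S$.

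\emph{Increments across scales.} Let $k_n=\lceil\beta^{-1}\log_2\ell\rceil$. For $0\le k\le k_n$ set
\[
z_k=C_2\kappa\ell\,2^{-k\beta},\qquad q_k=\lceil e^2z_k+(2+\gamma)\log\ell\rceil,
\]
where $C_2$ is the constant in~\eqref{eq:incr} below. For small $\kappa$ and large $n$, $\sum_kq_k\le\ell$. From the reserve, form disjoint groups indexed by $(k,i)$, $1\le i\le q_k$, whose sizes are independent Poisson variables with mean $n/(8\ell)$. If the reserve is exhausted, return zero for that evaluation half. Let $\widetilde u^{k,i}_h(x)\in\R^\cJ$ be the branch values fitted on group $(k,i)$ with bandwidth $h$, and put
\[
\xi_{0,i}=\widetilde u^{0,i}_{h_n}-\widehat u,\qquad
\xi_{k,i}=\widetilde u^{k,i}_{2^{-k}h_n}-\widetilde u^{k,i}_{2^{1-k}h_n}\quad(k\ge1).
\]

\emph{The weights.} With $\nabla$ acting on the argument $y$, define
\begin{equation}\label{eq:weights}
\widehat\omega_j(x)=\Biggl[\,\prod_{k=0}^{k_n}\ \sum_{q=0}^{q_k}\frac1{q!}\prod_{i=1}^q\{\xi_{k,i}(x)\cdot\nabla\}\Biggr]w_j^{\widehat S(x)}(y)\,\Bigg|_{y=\widehat u(x)}.
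\end{equation}
These weights vanish off $\widehat S(x)$. They sum to one because $\sum_jw_j^S\equiv1$. Write $G=\sum_j\widehat\omega_j\Delta_j$ for the regret of a weight vector.

\begin{proposition}[Bias and size of the debiased weights]\label{prop:weights}
For each $\epsilon>0$ there is $\kappa>0$ such that the following hold for all large $n$, all $P\in\cP$, and every pilot in $\cE$. Conditional on the pilot, and with an unlimited reserve,
\[
\sup_{x\in\supp P_X}\E|\widehat\omega(x)|^2\le n^{2\epsilon},\qquad\int|\E\,G(x)|\,dP_X(x)\le C\rho_n.
\]
\end{proposition}

Each factor in~\eqref{eq:weights} estimates a truncated Taylor expansion across one scale. Finer scales are noisier, but the H\"older condition makes their increments smaller, so they need fewer Taylor terms. The logarithm of the total variance inflation is then a convergent series times $\kappa\log n$, up to lower-order terms.

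\section{Discussion}\label{sec:disc}

The variance bound at ties is the minimax risk above the threshold $\beta\gamma=d/2$. It understates that risk by a constant factor at the threshold, or by an additive constant where it vanishes, and by a power of $n$ below it. The rate condition under which it was previously attained is therefore a property of the problem.

Our model is more specific than that of \citet{XG26}. It has Euclidean covariates, bounded outcomes, constant slopes, and explicit smoothness classes, and the necessity statements refer to these classes. Additional structure, such as a parametric treatment effect, can restore attainability. We have not determined the limit of $\cR_n$ at the threshold, or whether attainment at each fixed law is possible there. We also do not claim that (P4) is the weakest possible propensity condition. Finally, the estimators use $\beta$ and the constants of the class, and adaptation to them is not addressed.

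\clearpage
\part*{Proofs and additional results}
\setcounter{section}{0}
\renewcommand{\thesection}{S.\arabic{section}}
\renewcommand{\theHsection}{supp.\arabic{section}}

Sections~\ref{sec:lp} and~\ref{sec:upper} prove the upper bounds. Section~\ref{sec:pert} constructs the perturbed laws used in Sections~\ref{sec:param} and~\ref{sec:rough} for the lower bounds. Section~\ref{sec:rest} proves the remaining results. We repeatedly use the following consequence of (P3), obtained by integrating the tail: for $a>\gamma$ and $t>0$,
\begin{equation}\label{eq:marginint}
\int(1+\Delta_+/t)^{-a}\,dP_X\le Ct^\gamma.\tag{S.0}
\end{equation}

\section{Local polynomial fits and the error decomposition}\label{sec:lp}

Consider a sample of size $N$, or of Poisson size with mean $N$. Cover $[0,1]^d$ by a grid of cubes of side $h\le1$. For a grid cube $I$ with centre $x_I$, let $I^+$ be the concentric cube of side $3h$. Let $U_i$ list the monomials of degree less than $\beta$ in $(X_i-x_I)/h$. To fit a coordinate $f$ of $\mu_a$ on $I$, regress the corresponding coordinate of $Y_i$ on $U_i$, using the observations with $A_i=a$ and $X_i\in I^+$. Return zero unless the eigenvalues of $\widehat M=(Nh^d)^{-1}\sum U_iU_i^\top$ lie in $[c_*/2,2C_*]$, with $c_*,C_*$ as in the proof below. Call the result $\widetilde f_h$. Its value at $x$ depends only on observations within distance $2h$ of $x$.

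\begin{lemma}[Local fits]\label{lem:lp}
If $P\in\cP$ and $I$ meets $\supp P_X$, then for all $t>0$,
\[
P\Bigl(\sup_{I\cap[0,1]^d}|\widetilde f_h-f|>Ch^\beta+t\Bigr)\le Ce^{-cNh^dt^2},\qquad
\sup_{I\cap[0,1]^d}|\E\widetilde f_h-f|\le Ch^\beta+Ce^{-cNh^d}.
\]
The analogous bounds hold for second moments with exponent $\beta_0$, and for unknown propensities with exponent $\alpha$.
\end{lemma}

\begin{proof}
By (P1) and (P4), the measure $h^{-d}P(X\in\cdot\,\cap I^+,A=a)$, in the rescaled coordinates, has mass at least $\pi_0/C_X$ and density at most $C_X$. A nonzero polynomial has a null zero set. By compactness, the volume of the subset of $[-3/2,3/2]^d$ where a polynomial is at most $t$ in absolute value tends to zero with $t$, uniformly over unit coefficient vectors. The eigenvalues of $\E\widehat M$ therefore lie in an interval $[c_*,C_*]\subset(0,\infty)$ depending only on the model. Bernstein's inequality, for binomial or Poisson sampling, shows that the eigenvalue test fails with probability at most $Ce^{-cNh^d}$.

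When the test passes, the window contains at most $CNh^d$ observations. Subtract the Taylor polynomial of $f$ at a point of $I\cap[0,1]^d$. The error in the coefficients is $\widehat M^{-1}(Nh^d)^{-1}\sum U_i(R_i+\varepsilon_i)$, where $|R_i|\le Ch^\beta$ and the $\varepsilon_i$ are bounded and conditionally centred. The first part is $O(h^\beta)$. Given the covariates and arms, the second is centred and sub-Gaussian with variance proxy $C/(Nh^d)$. The fit is always bounded by a constant, so only bounded $t$ matter in the first claim. Both claims follow.
\end{proof}

A union bound over the grid gives~\eqref{eq:good}, using bandwidth $(\ell/n)^{1/(2b+d)}$ for a function of smoothness $b$.

In the next lemma and in Section~\ref{sec:upper}, $\E$ is conditional on the pilot, and $\|F\|^2=\E\int|F|^2dP_X$. As before, $\widehat\lambda=\sum_j\widehat\omega_jb_j$ and $G=\sum_j\widehat\omega_j\Delta_j$.

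\begin{lemma}[Error decomposition]\label{lem:decomp}
Uniformly over $P\in\cP$, the $L^2$ norm of $T_n-\Psi(P)-\Pn D_P$ is at most
\[
C\sup_{\cE}\Bigl[n^{-1/2}\bigl(\|G\|+\|\widehat\lambda-\lambda\|\bigr)+\bigl\{\E(P_XG)^2\bigr\}^{1/2}+r_ns_n\|\widehat\lambda\|\Bigr]+o(n^{-1/2}),
\]
where the supremum is over both halves and all pilots in $\cE$.
\end{lemma}

\begin{proof}
Treat each half separately. Because of clipping, $\cE^c$ contributes $O(n^{-1})$. Exhaustion of the reserve has probability at most $e^{-cn}$, so we may assume an unlimited reserve. On $\cE$, clipping only reduces the distance to the evaluation mean of $\Psi+D_P$. Since the weights sum to one,
\[
\widehat f-\Psi-D_P=-G+(\widehat\lambda-\lambda)^\top(\widehat\varphi-\mu)+\lambda^\top(\widehat\varphi-\varphi).
\]
The vectors $\lambda$ and $\widehat\varphi$ are bounded, and $\widehat\varphi-\varphi\to0$ uniformly on $\cE$. This bounds the variance of the evaluation mean given the training half. Block $a$ of $\widehat\varphi-\mu$ has conditional mean $(\widehat\mu_a-\mu_a)(1-\pi_a/\widehat\pi_a)$ given $X$. Hence $|P\widehat f-\Psi+P_XG|\le Cr_ns_nP_X|\widehat\lambda|$.
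\end{proof}

\section{Proofs of the upper bounds}\label{sec:upper}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}(i)]
On $\cE$, the eigenvalues of $\widehat\Gamma$ lie in a fixed compact subset of $(0,\infty)$, so $\widehat\lambda$ is bounded. There are finitely many sets $\widehat S$, and on each the shortest $\widehat\omega$ is an affine function of $\widehat\lambda$. Thus $\widehat\omega$ is bounded too.

Where $\Delta_+>4C_1r_n$, \eqref{eq:face} gives $\widehat S=\cA^*$. There $G=0$, and $\widehat\lambda-\lambda\to0$ uniformly because the minimizer is Lipschitz in $\Gamma$. The remaining set has probability $O(r_n^\gamma)$, and $|G|\le Cr_n$ on it. Hence $\|G\|+\|\widehat\lambda-\lambda\|\to0$ and $|P_XG|\le Cr_n^{1+\gamma}=o(n^{-1/2})$. Lemma~\ref{lem:decomp} and~\eqref{eq:product} give~\eqref{eq:AL}. Since $V$ is bounded, $\limsup_n\cR_n(\cQ)\le0$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}(ii)]
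Put $r=n^{-\beta/(2\beta+d)}$, so that $r^{1+\gamma}=n^{-1/2}$. A branch with gap $\Delta_j$ is selected only if some fitted branch value has error at least $\Delta_j/2$. By Lemma~\ref{lem:lp}, this has probability at most $C\exp(-c\Delta_j^2/r^2)$. Therefore $\{\E G(x)^2\}^{1/2}\le Cr\{1+\Delta_+(x)/r\}^{-1-\gamma}$. Minkowski's inequality and~\eqref{eq:marginint} give $\{\E(P_XG)^2\}^{1/2}\le Cn^{-1/2}$. The weights are bounded, so Lemma~\ref{lem:decomp} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weights}]
Fix $x\in\supp P_X$, and write $|\cdot|_1$ for the $\ell^1$ norm on $\R^\cJ$.

Step 1: Increments. The vectors $\xi_{k,i}$ are independent, and their mean $v_k$ does not depend on $i$. With $N=n/(8\ell)$ and $h=2^{-k}h_n$, we have $(Nh^d)^{-1}=8r_n^22^{kd}$. This is at most $n^{-c}$ for all $k\le k_n$. Lemma~\ref{lem:lp} and~\eqref{eq:good} therefore give a constant $C_2$, independent of $\kappa$, with
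\begin{equation}\label{eq:incr}
|v_k|_1\le C_2r_n2^{-k\beta}=z_k\delta,\qquad
\bigl(\E|\xi_{k,i}|_1^2\bigr)^{1/2}\le C_2r_n2^{kd/2}=2^{k(\beta+d/2)}z_k\delta.
\end{equation}
The sum $\bar u=\widehat u+\sum_kv_k$ telescopes to the mean of the fit at the finest bandwidth. Hence $|\bar u-u|_1\le Cr_n2^{-k_n\beta}\le C\delta$.

Step 2: Derivatives. The density of $W_j$ has Fourier transform supported in $[-1,1]$. Bernstein's inequality states that such a function satisfies $\int|f'|\le\int|f|$ \citep{Boas}. Each derivative of this density therefore has $L^1$ norm at most one. The function $w_j^S$ is an indicator convolved with the density of $-\delta W$. Thus $\|w_j^S\|_*\le1$, where
\[
\|F\|_*=\sup_\nu\delta^{|\nu|}\sup_y|\partial^\nu F(y)|
\]
and $\nu$ ranges over all multi-indices. In this norm, translations are isometries and $v\cdot\nabla$ has operator norm at most $|v|_1/\delta$.

Step 3: Second moment. Expand~\eqref{eq:weights}, and apply Minkowski's inequality, independence and~\eqref{eq:incr}:
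\[
\bigl(\E\,\widehat\omega_j^2\bigr)^{1/2}\le\prod_k\sum_{q\le q_k}\frac{\{2^{k(\beta+d/2)}z_k\}^q}{q!}\le\exp\Bigl[\sum_k\{z_k+(\beta+d/2)kq_k\log2\}\Bigr].
\]
Since $\sum_k(1+k)2^{-k\beta}<\infty$ and $k_n=O(\log\ell)$, the exponent is at most $C\kappa\ell+C(\log\ell)^3$, with $C$ independent of $\kappa$. Taking $\kappa$ small proves the first claim.

Step 4: Mean. By independence, $\E\widehat\omega_j=(\prod_kH_k)w_j^{\widehat S}(\widehat u)$, where $H_k=\sum_{q\le q_k}(v_k\cdot\nabla)^q/q!$. By Taylor's formula, $H_k$ differs from translation by $v_k$, in operator norm, by at most
\[
\frac{z_k^{q_k+1}}{(q_k+1)!}\le\Bigl(\frac{ez_k}{q_k+1}\Bigr)^{q_k+1}\le e^{-q_k}\le\ell^{-2-\gamma}.
\]
Consequently, for large $n$,
\begin{equation}\label{eq:meanweight}
\bigl|\E\widehat\omega_j-w_j^{\widehat S}(\bar u)\bigr|\le(1+\ell^{-2-\gamma})^{k_n+1}-1\le\ell^{-1-\gamma}.
\end{equation}

Step 5: Regret. By~\eqref{eq:face}, $\widehat S$ contains an active branch $j^*$. Since $|\bar u-u|_1\le C\delta$ and $P(|W_j|>t)\le Ct^{1-s}$,
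\[
w_j^{\widehat S}(\bar u)\le P\{\delta(W_j-W_{j^*})\ge\Delta_j-C\delta\}\le C(1+\Delta_j/\delta)^{1-s}.
\]
Active branches contribute nothing to $G$. Combining this bound with~\eqref{eq:face} and~\eqref{eq:meanweight} gives
\[
|\E G|\le C\delta(1+\Delta_+/\delta)^{2-s}+Cr_n\ell^{-1-\gamma}\1\{\Delta_+\le4C_1r_n\}.
\]
As $s-2>\gamma$, the integral is at most $C\delta^{1+\gamma}+C(r_n/\ell)^{1+\gamma}\le C\rho_n$ by~\eqref{eq:marginint} and (P3).
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}(iii), and of Theorem~\ref{thm:tiefree}]
Use the weights~\eqref{eq:weights}. By~\eqref{eq:face}, $G$ vanishes where $\Delta_+>4C_1r_n$, so $\|G\|^2\le Cn^{2\epsilon}r_n^{2+\gamma}$. Each group is a Poisson process. Given the pilot, $G(x)$ and $G(x')$ are therefore independent when $x$ and $x'$ are more than $4h_n$ apart. Thus
\[
\Var(P_XG)\le Ch_n^d\|G\|^2\le C\ell\,n^{2\epsilon-1}r_n^\gamma,\qquad
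\{\E(P_XG)^2\}^{1/2}\le C\rho_n+C\ell^{1/2}n^{\epsilon-1/2}r_n^{\gamma/2}.
\]
Also $\|\widehat\lambda\|\le Cn^\epsilon$. If $\beta\gamma<d/2$, then $\rho_n\ge n^{c-1/2}$. For small $\epsilon$, every term in Lemma~\ref{lem:decomp} is $O(\rho_n)$, and so is the $L^2$ norm of $\Pn D_P$.

Now let $\beta\gamma\ge d/2$, so that $\gamma>0$ and $\rho_n=o(n^{-1/2})$. If there are no ties, $\widehat S$ is the active singleton wherever $\Delta_+>4C_1r_n$, and there $\widehat\lambda=\lambda$. Hence $\|\widehat\lambda-\lambda\|\le Cn^\epsilon r_n^{\gamma/2}$. For small $\epsilon$, every term in Lemma~\ref{lem:decomp} is $o(n^{-1/2})$.
\end{proof}

\section{Perturbations inside the model}\label{sec:pert}

Fix an interior law $P$. For a bounded field $e=(e_a)_a:[0,1]^d\to\R^{Kp}$, put
\[
\zeta[e]=e_A(X)^\top\Sigma_A(X)^{-1}\{Y-\mu_A(X)\}.
\]
This function is centred given $(X,A)$ and has second moment $e^\top\Gamma^{-1}e$ given $X$. For small $e$, multiplying the conditional outcome law by $1+\zeta[e]$ changes $\mu$ to $\mu+e$.

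\begin{lemma}[Smooth tie-preserving directions]\label{lem:field}
For each $\epsilon>0$ there are a smooth field $e$ and a bounded function $g$ with the following properties. For small $|t|$, replacing $\mu$ by $\mu+te$ preserves every active set, changes $m$ to $m+tg$, and multiplies positive gaps by $1+O(t)$ uniformly. Moreover,
\[
\E_P[2g-e^\top\Gamma^{-1}e]\ge\E_P[\lambda^\top\Gamma\lambda]-\epsilon.
\]
\end{lemma}

\begin{proof}
Let $e^*=\Gamma\lambda$. The first-order condition defining $\lambda$ gives $b_j^\top e^*=\lambda^\top\Gamma\lambda=e^{*\top}\Gamma^{-1}e^*$ for every active $j$. For nonempty $S\subseteq\cJ$, let $\Pi_S$ be the orthogonal projection onto the vectors $v$ for which $b_j^\top v$ is constant over $j\in S$.

Choose compact sets $F_S\subseteq\{\cA^*=S\}$ whose union has probability close to one. They are disjoint and the gaps are continuous. We can therefore choose smooth cutoffs $0\le\chi_S\le1$ with disjoint supports, such that $\chi_S=1$ on $F_S$ and all branches outside $S$ have gaps bounded away from zero on $\supp\chi_S$. Let $\widetilde e$ be a smooth approximation of $e^*$ in $L^2(P_X)$ with the same coordinatewise bound. Put $e=\sum_S\chi_S\Pi_S\widetilde e$.

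On $\supp\chi_S$, all branches in $S$ move by the same amount, and the others move by $O(t)$ and stay inactive. This proves the first assertions, with $g=b_j^\top e$ for active $j$. Since $\Pi_Se^*=e^*$ on $F_S$, the field $e$ can be made arbitrarily close to $e^*$ in $L^2(P_X)$. This gives the inequality.
\end{proof}

Now let $P$ also be tied. In a cube witnessing the tie, take a point where $|\cA^*|$ is smallest. By continuity, there is a closed cube $U_0\subseteq\supp P_X$ around it on which $\cA^*$ is a constant set $S_0$, with $|S_0|\ge2$ and $\Delta_+\ge t_0>0$. Since the slopes are distinct, there is a vector $v$ for which $b_j^\top v$ is not constant over $S_0$. Then
\begin{equation}\label{eq:kink}
\Phi(\theta):=\max_{j\in S_0}\theta\,b_j^\top v=a_1\theta+a_2|\theta|,\qquad a_2>0.
\end{equation}
Let $U$ be a closed cube in the central half of $U_0$, tiled by $M$ cells of side $h$. The bump $\psi_i$ on cell $i$ is a rescaled copy of a function $\psi$ on $[-1/2,1/2]^d$, extended by zero. We also define a base law $P'$. There are two cases.
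\begin{itemize}[leftmargin=1.5em,itemsep=2pt]
\item If $\beta\gamma\le1$, take $\psi(z)=(1-4|z|_2^2)_+^\beta$ and $P'=P$.
\item If $\beta\gamma>1$, take a smooth $0\le\psi\le1$, supported in the open cell and equal to one on its central cube of half the side. Obtain $P'$ from $P$ by spreading the covariate mass of each cell uniformly over that central cube. The conditional laws are unchanged.
\end{itemize}
In both cases $\|\psi\|_\beta<\infty$, and for all $y>0$,
\begin{equation}\label{eq:bump}
P'_X(0<\psi_i\le y)\le Ch^dy^\gamma,\qquad\int\psi_i\,dP'_X\asymp h^d.
\end{equation}
In the first case this uses the bound $Cy^{1/\beta}$ on the volume of $\{0<\psi\le y\}$. Also $\int F\,dP'_X-\int F\,dP_X\to0$ as $h\to0$ for every bounded measurable $F$. This is clear for continuous $F$, and it extends by $L^1$ approximation because the densities are bounded.

With $\bar m=m-\Psi(P')$, $\zeta_i=\zeta[\psi_iv]$, and $e$ from Lemma~\ref{lem:field}, define
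\begin{equation}\label{eq:Q}
\frac{dQ_{t,\theta}}{dP'}=\{1+t\bar m(X)\}\Bigl\{1+t\zeta[e]+\sum_{i=1}^M\theta_i\zeta_i\Bigr\}.
\end{equation}
If $P$ is not tied, we use only $P'=P$ and $\theta=0$.

\begin{lemma}[Admissibility]\label{lem:adm}
There is $c_1>0$, independent of $e$, with the following property. Suppose that $h$ and $|t|$ are sufficiently small and that
\begin{equation}\label{eq:budget}
Mh^d\le c_1,\qquad\max_i|\theta_i|\le c_1h^\beta,\qquad h^d\sum_{i:\theta_i\ne0}|\theta_i|^{-\gamma}\le c_1.
\end{equation}
Then $Q_{t,\theta}\in\cP(P,\eta)$, and
\begin{equation}\label{eq:target}
\Psi(Q_{t,\theta})=\int(1+t\bar m)\Bigl\{m+tg+\sum_i\Phi(\theta_i)\psi_i\Bigr\}dP'_X.
\end{equation}
For $t=0$, the same holds for countably many such cubes $U$, each with its own small cell side $h$, provided their $4h$-neighbourhoods are disjoint and the first and third conditions in~\eqref{eq:budget} hold after summation over the cubes.
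\end{lemma}

\begin{proof}
The propensities are unchanged, and the conditional mean is $\mu+te+\sum_i\theta_i\psi_iv$. On $U$, the branches outside $S_0$ keep gaps of at least $t_0/2$. This gives~\eqref{eq:target}. The total variation distance from $P$ is at most $P_X(U)+o(1)$.

Condition (P2). The bumps have disjoint supports, so the change in $\mu$ has $\beta$-norm at most $Cc_1+O(t)$. Its $\beta_0$-norm is $O(h^{\beta-\beta_0}+|t|)$. The second moments change by this field multiplied by fixed functions built from the first three moments and $\Sigma_a^{-1}$. Those functions have finite $\beta_0$-norm. Interiority now gives (P2).

Condition (P3). Outside $U$, the gaps and the density change by factors $1+O(t)$. Inside $U$, a positive gap is at least $t_0/2$ or at least $c|\theta_i|\psi_i$. By~\eqref{eq:bump}, the probability of a positive gap at most $y$ is bounded by
\[
\{1+O(t)\}\Bigl\{\tfrac12C_M+P_X(U)(2/t_0)^\gamma+Ch^d\sum_{\theta_i\ne0}|\theta_i|^{-\gamma}\Bigr\}y^\gamma\le C_My^\gamma
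\]
when $c_1$ is small.

Condition (P1). Put $C'=C_X/5^d$. It suffices to show that $P'$ satisfies (P1) with constant $4^dC'$, and only $\beta\gamma>1$ needs an argument. The density of $P'_X$ is at most $2^dC'$. By Lebesgue differentiation, $P_X$ has density at least $1/(2^dC')$ on $U_0$. Take $x\in\supp P'_X$. If every cell meeting $B(x,r)$ has side at most $r/2$, then
\[
P'_X\{B(x,r)\}\ge P_X\{B(x,r/2)\}\ge r^d/(2^dC').
\]
Otherwise $r<2h$ for a cube $U$ meeting $B(x,r)$, and the ball lies in the $4h$-neighbourhood of $U$. If $x$ is in the central cube of a cell, the ball contains a cube of side $r/4$ on which the density is at least $1/C'$. If not, $x$ is outside the interior of $U$, and half of the ball carries the original density. In each case the mass is at least $r^d/(4^dC')$.

Each step applies without change to several cubes.
\end{proof}

\section{Lower bounds at the parametric rate}\label{sec:param}

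\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:main}(i) and~(ii)]
We may assume that $T_n$ is bounded. Fix $\epsilon>0$, the field $e$ of Lemma~\ref{lem:field}, and $H>0$. Let $t=y/\sqrt n$, where $y$ has prior density $p_H(y)=H^{-1}\cos^2\{\pi y/(2H)\}$ on $[-H,H]$. Its Fisher information is $\pi^2/H^2$. In this proof, $\pi$ without a subscript is the numerical constant.

Step 1: The priors on $\theta$. Under prior~0, $\theta=0$. For part~(i) this is the only prior, and $P'=P$. For part~(ii), fix $U$ with volume at most $c_1$, tile it with $h\asymp n^{-1/(2\beta+d)}$, and put $\varrho=c_1h^\beta$. Form $N=\lfloor c_2h^{-d/2}\rfloor$ disjoint blocks of $N'=\lfloor M/N\rfloor$ cells. Under prior~1, independently in each block, one uniformly chosen cell receives $\theta_i=\pm\varrho$ with a fair sign. All other coordinates are zero.

Because $\beta\gamma=d/2$, a small $c_2$ gives both~\eqref{eq:budget} and $N\le N'$. Note that $n\varrho^2h^d\asymp1$ and $Nh^d\to0$. The active sets of $Q_{t,\theta}$ differ from those of $P$ only on the $N$ selected cells. Hence $V(Q_{t,\theta})\to V(P)$ uniformly.

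Step 2: The van Trees identity. Let $s_{t,\theta}$ be the derivative in $t$ of the logarithm of~\eqref{eq:Q}. It equals $\bar m+\zeta[e]+o(1)$ uniformly. The score for $y$ in the joint law is
\[
S_\theta=n^{-1/2}\sum_{l=1}^ns_{t,\theta}(O_l)+p_H'(y)/p_H(y).
\]
Put $E_\theta=\sqrt n\{T_n-\Psi(Q_{t,\theta})\}$. Under either prior, integration by parts in $y$ and~\eqref{eq:target} give
\begin{align*}
\E[E_\theta S_\theta]&=\E[\partial_t\Psi(Q_{t,\theta})]=\Var_Pm+\E_Pg+o(1),\\
\E[S_\theta^2]&=\Var_Pm+\E_P[e^\top\Gamma^{-1}e]+\pi^2/H^2+o(1).
\end{align*}
The remainders do not depend on $T_n$. Lemma~\ref{lem:field} therefore yields
\begin{equation}\label{eq:vantrees}
\E[E_\theta^2]\ge V(P)-\epsilon-\pi^2/H^2+\E[(E_\theta-S_\theta)^2]-o(1).
\end{equation}
Use prior~0, drop the nonnegative term, and let $n\to\infty$, $H\to\infty$ and $\epsilon\to0$. This proves $\liminf_n\cR_n(\cQ)\ge0$ and completes part~(i).

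Step 3: The priors cannot be separated. Fix $y$. Then $dQ_{t,\theta}/dQ_{t,0}=1+\sum_i\theta_i\zeta_i/(1+t\zeta[e])$. The summands are centred under $Q_{t,0}$ and have disjoint supports. Let $\iota_i\le Ch^d$ be the second moment of $\zeta_i/(1+t\zeta[e])$. For independent draws $\theta,\theta'$ from prior~1, the $\chi^2$-divergence of the mixture from $Q_{t,0}^n$ satisfies
\begin{align*}
1+\chi^2&=\E\Bigl(1+\sum_i\theta_i\theta_i'\iota_i\Bigr)^n\le\E\exp\Bigl(n\sum_i\theta_i\theta_i'\iota_i\Bigr)\\
&\le\Bigl\{1+\frac{\cosh(Cn\varrho^2h^d)-1}{N'}\Bigr\}^N\le C_3.
\end{align*}
For large $n$, the constant $C_3$ does not depend on $\epsilon$ or $H$. The same bound holds for the joint laws $\mathbb M_0,\mathbb M_1$ of $y$ and the data. By Cauchy--Schwarz and Jensen's inequality,
\[
\int\min(d\mathbb M_0,d\mathbb M_1)\ge\tfrac12\Bigl(\int\sqrt{d\mathbb M_0\,d\mathbb M_1}\Bigr)^2\ge\frac1{2C_3}.
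\]

Step 4: The target moves but the score does not. By~\eqref{eq:kink} and~\eqref{eq:target}, under prior~1,
\[
\sqrt n\{\Psi(Q_{t,\theta})-\Psi(Q_{t,0})\}=d_n+o_{L^2}(1),\qquad d_n=\sqrt n\,a_2\sum_i\E|\theta_i|\int\psi_i\,dP'_X.
\]
Indeed, the blocks are independent, so the variance is $O(n\varrho^2h^{2d}N)=o(1)$. Moreover $d_n\asymp\sqrt n\,\varrho Nh^d\asymp1$, and $d_n$ does not depend on $\epsilon$ or $H$.

Given $(y,\theta)$, the difference $S_0-S_\theta$ has variance $o(1)$ and mean
\[
\sqrt n\sum_i\theta_i\,\E_{P'}[(1+t\bar m)\zeta_is_{t,0}].
\]
Each expectation in this sum is $O(h^d)$. The signs are independent, so this mean has second moment $O(n\varrho^2h^{2d}N)=o(1)$. Put $\Xi=E_0-S_0$, a function of $y$ and the data alone. We have shown that $E_\theta-S_\theta=\Xi-d_n+o_{L^2}(1)$ under prior~1.

Step 5: Conclusion. Since $\Xi^2+(\Xi-d_n)^2\ge d_n^2/2$, the average over the two priors of $\E[(E_\theta-S_\theta)^2]$ is at least
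\[
\tfrac14\bigl\{\mathbb M_0\Xi^2+\mathbb M_1(\Xi-d_n)^2\bigr\}-o(1)\ge\frac{d_n^2}{16C_3}-o(1).
\]
Average~\eqref{eq:vantrees} over the priors, and let $n\to\infty$, $H\to\infty$ and $\epsilon\to0$. This gives $\liminf_n\cR_n(\cQ)>0$.
\end{proof}

\section{The lower bound below the threshold}\label{sec:rough}

The margin condition requires moment-matched priors with no small nonzero atoms. The next lemma constructs them.

\begin{lemma}[Moment matching with a gap]\label{lem:moments}
For each $k\ge1$ there are probability measures $\nu_0,\nu_1$ on $\{0\}\cup\{z:1/(k+1)\le|z|\le1\}$ with the same first $k$ moments and
\[
\int|z|\,d\nu_1-\int|z|\,d\nu_0\ge\frac1{8(k+1)}.
\]
\end{lemma}

\begin{proof}
Let $N=2k+2$, and let $F(y)=\sum_{|j|\le k}\{1-|j|/(k+1)\}e^{\mathrm ijy}\ge0$ be the Fej\'er kernel. For $b\in\{0,1\}$, let $\nu_b$ put mass $F(j\pi/N)/N$ at $\sin(j\pi/N)$ for each $0\le j<2N$ with $j\equiv b\pmod2$. Nonzero atoms have absolute value at least $\sin(\pi/N)\ge1/(k+1)$.

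If $H(y)=F(y)f(\sin y)$ is continuous with absolutely summable Fourier coefficients $\widehat H$, then
\[
\int f\,d\nu_b=\sum_{r\in\mathbb Z}(-1)^{br}\widehat H(rN).
\]
For a polynomial $f$ of degree at most $k$, only $r=0$ contributes. Thus both measures have mass one and their first $k$ moments agree.

Now take $f(z)=|z|$. The Fourier coefficient of $|\sin y|$ at frequency $j$ is $-2/\{\pi(j^2-1)\}$ for even $j$ and zero for odd $j$. The coefficients of $F$ are nonnegative, so $\widehat H(rN)\le0$ for $r\ne0$. The even-frequency coefficients of $F$ sum to $\{F(0)+F(\pi)\}/2\ge(k+1)/2$. Hence $-\widehat H(\pm N)\ge(k+1)/\{\pi(3k+2)^2\}$. The difference of the two integrals is $-2\sum_{r\text{ odd}}\widehat H(rN)\ge4/\{9\pi(k+1)\}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}(iii)]
Take $t=0$, $h=h_n$ and $\varrho=c_1r_n$. Then
\[
\Lambda:=n\varrho^2\max_i\E_{P'}\zeta_i^2\le C_4\ell.
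\]
Put $k=\lceil(eC_4+4)\ell\rceil$ and $M=\lfloor c_2(r_n/\ell)^{\gamma/d}/h_n\rfloor^d$. Thus $Mh^d\asymp(r_n/\ell)^\gamma$, and $n^c\le M\le n$ because $\beta\gamma<d$. Under prior $b\in\{0,1\}$, let the $\theta_i/\varrho$ be independent with law $\nu_b$. Every nonzero $|\theta_i|$ is at least $\varrho/(k+1)\asymp r_n/\ell$. Hence~\eqref{eq:budget} holds when $c_2$ is small.

Step 1: The mixtures are close. The $\zeta_i$ have disjoint supports. The likelihood ratio of mixture $b$ with respect to $P'^n$ is therefore $\prod_iL_{i,b}$, where
\[
L_{i,b}=\int\prod_{l=1}^n\{1+\varrho z\,\zeta_i(O_l)\}\,d\nu_b(z)=\sum_{q=0}^n\varrho^q\Bigl(\int z^qd\nu_b\Bigr)\mathsf e_{i,q}
\]
and $\mathsf e_{i,q}$ is the $q$th elementary symmetric polynomial in $\zeta_i(O_1),\dots,\zeta_i(O_n)$. Under $P'^n$ these polynomials are orthogonal in $q$, with second moments $\binom nq(\E_{P'}\zeta_i^2)^q$. Moment matching gives
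\begin{equation}\label{eq:chi}
\E(L_{i,1}-L_{i,0})^2\le4\sum_{q>k}\frac{\Lambda^q}{q!}\le4e^{e\Lambda-k}\le4n^{-4}.
\end{equation}
Given all covariates and arms, the factors for different cells are independent, nonnegative, and have mean one. Replacing them one at a time shows that the mixtures are within total variation distance $Mn^{-2}\le1/n$.

Step 2: The targets are separated. By~\eqref{eq:target}, $\Psi(Q_{0,\theta})=\Psi(P')+\sum_i\Phi(\theta_i)\int\psi_i\,dP'_X$. By~\eqref{eq:kink}, \eqref{eq:bump} and Lemma~\ref{lem:moments}, its two prior means differ by at least $cMh^d\varrho/(k+1)\ge4c_3\rho_n$ for some $c_3>0$. Under either prior, its standard deviation is $O(\varrho h^d\sqrt M)=O(\rho_n\ell/\sqrt M)=o(\rho_n)$.

Step 3: Testing. Compare $T_n$ with the midpoint of the two prior means. If this test chooses the wrong prior, then either $|T_n-\Psi|\ge c_3\rho_n$ or the target is more than $c_3\rho_n$ from its prior mean. The second event has probability $o(1)$. By Step~1, the average over the two priors satisfies
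\begin{equation}\label{eq:prob}
\E\,Q_{0,\theta}^n\{|T_n-\Psi(Q_{0,\theta})|\ge c_3\rho_n\}\ge\tfrac12-o(1),
\end{equation}
uniformly over estimators. This proves the lower bound.
\end{proof}

\section{Proofs of the remaining results}\label{sec:rest}

\begin{proof}[Proof of Corollary~\ref{cor:pointwise}]
We superpose the preceding construction at a sequence of sample sizes, as in the individual lower bounds of \citet{AGK}. Choose disjoint open cubes $W_1,W_2,\dots$ in the central half of $U_0$. Stage $j$ uses a tiled cube whose $4h$-neighbourhood lies in $W_j$. Reduce $c_2$ at stage $j$ so that the first and third conditions in~\eqref{eq:budget} hold with $2^{-j}c_1$. Then~\eqref{eq:prob} holds with a constant $c_{3,j}>0$. Choose increasing sample sizes $n_j$ so large that $\epsilon_{n_j}\le c_{3,j}$ and the right side of~\eqref{eq:prob} is at least $1/4$.

Apply all stages at once, drawing their priors and parameters independently. By Lemma~\ref{lem:adm}, this produces a random law $Q\in\cP(P,\eta)$. Condition on all stages except $j$. They change the base law only outside $W_j$, and they add a constant to the target, so the proof of~\eqref{eq:prob} is unaffected. Thus
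\[
\E\,Q^{n_j}\{|T_{n_j}-\Psi(Q)|\ge\epsilon_{n_j}\rho_{n_j}\}\ge1/4\qquad\text{for every }j.
\]
Fatou's lemma for bounded sequences shows that the limit superior of these probabilities has expectation at least $1/4$. Some realization of $Q$ therefore has the stated property. For the last assertion, take $\epsilon_n=1/\ell$ and note that $\sqrt n\rho_n/\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:partial}]
The contrast $\tau=u_1-u_2$ has finite $\beta$-norm. Let $Z$ be the set of Lebesgue density points of $\{\tau=0\}$ in the open cube. By (P1), its volume $|Z|$ lies in $(0,1)$. At $x\in Z$, the Taylor polynomial of $\tau$ of degree less than $\beta$ vanishes. Otherwise its lowest nonzero homogeneous part would make $\tau$ nonzero on an open cone near $x$. Hence $|\tau(y)|\le C\dist(y,Z)^\beta$.

For $0<r\le1$, let $Z_r=\{y\in[0,1]^d:\dist(y,Z)<r\}$ and $w=\{1-\dist(\cdot,Z)/r\}_+$. This Lipschitz function equals one on $Z$ and zero off $Z_r$, and its gradient vanishes almost everywhere on both sets. The Poincar\'e inequality on the cube gives
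\[
\min(|Z|,1-|Z_r|)\le\int\Bigl|w-\int w\Bigr|\le C\int|\nabla w|\le C|Z_r\setminus Z|/r.
\]
Either $1-|Z_r|\ge(1-|Z|)/2$, or $|Z_r\setminus Z|\ge(1-|Z|)/2$. In both cases $|Z_r\setminus Z|\ge cr$. Almost every point of this set has $0<|\tau|\le Cr^\beta$, and the covariate density is bounded below. Condition (P3) gives $cr\le Cr^{\beta\gamma}$. Letting $r\to0$ proves $\beta\gamma\le1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:L1}]
Take $\gamma=0$, two branches $\pm f$, and $P_X$ equal to Lebesgue measure.

For the upper bound, randomization splits the observation into independent white-noise copies whose precisions sum to at most $n$ \citep{Nem}. Use precision $n/4$ for the pilot, $n/4$ for an evaluation copy $Z'$, and $n/(8\ell)$ for each group. On each grid cube $I$, project a copy onto the polynomials of degree less than $\beta$ in $L^2(I^+\cap[0,1]^d)$. These projections have bias $O(h^\beta)$ and Gaussian noise of variance $O(1/(Nh^d))$ at precision $N$. They therefore satisfy the bounds of Lemma~\ref{lem:lp}, and they are independent on disjoint windows. Only these properties were used to prove Proposition~\ref{prop:weights} and to bound $\Var(P_XG)$.

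Let $T_n=\int(\widehat\omega_+-\widehat\omega_-)\,dZ'$, clipped to $[0,L]$. Before clipping, its conditional mean given the weights is $\int|f|-\int G$, and on $\cE$ its expected conditional variance is $O(n^{2\epsilon-1})$. Its error is thus $O(\rho_n)$ in $L^2$.

For the lower bound, take $f=\sum_i\theta_i\psi_i$ with the priors of Section~\ref{sec:rough}. The cells are independent. The likelihood ratio on cell $i$ has a Hermite expansion in which the coefficients of $\theta_i^q$ are orthogonal, with second moments $(n\int\psi_i^2)^q/q!$. Hence~\eqref{eq:chi} holds with $\Lambda=n\varrho^2\int\psi_i^2$. Since $\int|f|=\sum_i|\theta_i|\int\psi_i$, Steps~2 and~3 apply unchanged.
\end{proof}

\end{document}
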